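\documentclass[a4paper,12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}

\title{The De Giorgi--Nash theorem and Hilbert's nineteenth problem on Wiener space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider uniformly elliptic equations in divergence form on an abstract Wiener space. For measurable coefficients we prove a dimension free De Giorgi--Nash theorem: solutions have $c\log p/p$ derivatives in $L^p$ for large $p$, and this order is optimal. In particular bounded solutions are H\"older continuous on almost every finite dimensional section. We deduce that minimizers of smooth uniformly convex functionals are smooth in the sense of Malliavin.
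\end{abstract}

\vspace{10pt}
\noindent\textbf{Keywords:} De Giorgi--Nash theorem, Wiener space, Malliavin calculus, quasilinear elliptic equation, dimension free estimate.

\vspace{10pt}
\noindent\textbf{AMS 2020 subject classification:} 35R15, 35B65, 49N60, 60H07.

\section{Introduction}

This paper is concerned with the regularity of weak solutions of uniformly elliptic equations on an abstract Wiener space. The question behind it is Hilbert's nineteenth problem for functions of infinitely many variables: is a minimizer of a smooth uniformly convex integral functional smooth? In $\R^n$ the answer rests on the theorem of De Giorgi and Nash \cite{DG,Nash} on equations with measurable coefficients. The tools of that theory are missing on Wiener space. The measure is not doubling, there is no Sobolev embedding, and Harnack's inequality is false already for constant coefficients \cite{BG}. As far as we know, both the nonlinear problem and its linear counterpart have remained open.

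We settle both. Theorem \ref{th:linear} says that, for large $p$, an $L^p$ solution of a linear equation with measurable coefficients and $L^p$ data has
\[
\alpha_p=c\,\frac{\log p}{p}
\]
derivatives in $L^p$, where $c>0$ depends only on the ellipticity ratio. The essential point is that $p\alpha_p\to\infty$. It implies that bounded solutions are H\"older continuous on almost every $k$-dimensional section, for every $k$. The order $\log p/p$ cannot be improved (Proposition \ref{prop:sharp}). Theorem \ref{th:hilbert} says that minimizers of smooth uniformly convex functionals, and more generally solutions of the corresponding quasilinear equations, have Malliavin derivatives of all orders in all $L^q$, $q<\infty$. The ellipticity ratio is arbitrary, and no trace or Hilbert--Schmidt condition is put on the integrand. The linear result is local and the nonlinear one concerns equations on the whole space. We do not discuss analyticity.

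The proof of the linear result goes as follows. We approximate the solution in $L^p$ by Sobolev functions and improve the approximation one step at a time. If $v$ is the current error, the measures with densities $v_+^p$ and $v_-^p$ live near the extreme values of $v$. A logarithmic energy estimate, with a weight which interpolates between $v_+^p$ and a measure charging $\{v\le0\}$, shows that they are farther apart than the ordinary energy estimate predicts, by a factor $\log p$. We can therefore subtract a small multiple of a slowly varying function which reduces the error. In the nonlinear case this estimate lets us absorb the critical term in the energy inequalities for finite dimensional approximations, uniformly in the dimension.

For measurable coefficients, the perturbation argument of Meyers \cite{Meyers} together with the boundedness of the Gaussian Riesz transforms gives a gradient in $L^{2+\varepsilon}$. For a general ellipticity ratio this yields continuity only on sections of dimension at most two. Continuity results and Harnack inequalities on infinite products of compact spaces are due to Bendikov and Saloff-Coste \cite{BSC}. There the diffusion rates of the factors grow, so that the space is close to a finite dimensional one at each scale. Here all directions have the same rate. Dimension free $W^{2,2}$ estimates for Kolmogorov operators with a constant diffusion coefficient are proved in \cite{CF,DL}, and second order $L^2$ estimates for the $p$-Laplacian on RCD spaces in \cite{BV}. Convex variational problems on Wiener space and the convexity of their minimizers are studied in \cite{CGN}. In \cite{RS}, H\"older estimates on finite dimensional sections are obtained by applying an embedding theorem to sections of approximating functions, for Kolmogorov equations whose second order term involves finitely many variables. Lemma \ref{lem:sections} below is a step of the same kind. For the dependence of the H\"older exponent on the ellipticity ratio in a fixed dimension see \cite{BoGi,Guerra}.

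Several of our tools are classical. Logarithmic test functions go back to Nash and Moser \cite{Moser,Nash}. The interpolation in Lemma \ref{lem:bridge} is an entropic interpolation, for which see \cite{Leonard}. The use of a H\"older estimate to absorb a critical term comes from Ladyzhenskaya and Ural'tseva \cite{LU}. Background on Wiener space and on the Ornstein--Uhlenbeck semigroup can be found in \cite{BGL,Bogachev,Nualart}.

The paper is organized as follows. We finish the Introduction by describing the variational problem. Section \ref{sec:prelim} fixes the notation and collects estimates for the Ornstein--Uhlenbeck semigroup and for finite dimensional sections. In Section \ref{sec:main} we prove the linear estimate, show that it is optimal, and apply it to the nonlinear equation.

\subsection{Motivation from the calculus of variations}

Let $\gamma$ be a centered Gaussian measure with Cameron--Martin space $H$. Denote by $\nabla$ the derivative along $H$ and by $\delta$ its adjoint. Consider the functional
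\begin{equation}\label{eq:J}
J(u)=\int\Big(F(\nabla u)+\frac\lambda2u^2-fu\Big)\,d\gamma,
\end{equation}
where $\lambda\ge0$, $f$ is smooth, and $F\colon H\to\R$ satisfies $I\le D^2F\le\Lambda I$ and has bounded derivatives of every order greater than two. Examples are
\[
F(\xi)=\frac12|\xi|^2+\sum_{j=1}^N\sqrt{1+|T_j\xi|^2},
\qquad
F(\xi)=\frac12|\xi|^2+K\sum_i\Big(\sqrt{1+\xi_i^2}-1\Big),
\]
where the $T_j$ are bounded operators, $K>0$, and $\xi_i$ are the coordinates of $\xi$ in an orthonormal basis. A minimizer exists if $\lambda>0$ or $\int f\,d\gamma=0$, and it solves
\[
\delta\big(DF(\nabla u)\big)+\lambda u=f .
\]
Differentiating this equation once gives a dimension free bound for $\nabla^2u$ in $L^2$. Differentiating it twice gives, formally,
\begin{equation}\label{eq:critical}
\int|\nabla^3u|^2\,d\gamma\le C\int|\nabla^2u|^4\,d\gamma+C,
\end{equation}
and the right hand side is not controlled by the previous step.

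In $\R^n$ one gets past this point by observing that the components of $\nabla u$ solve linear equations with the measurable coefficient $D^2F(\nabla u)$. They are therefore H\"older continuous, and Schauder theory applies. One cannot let $n\to\infty$ in this argument, because the H\"older exponent of the linear theory tends to zero. Our aim is to find the part of the De Giorgi--Nash estimate which survives in the limit, and to show that it is enough to close \eqref{eq:critical} and its higher order versions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Let $(X,H,\gamma)$ be an abstract Wiener space. The case $X=H=\R^n$ with the standard Gaussian measure is included, and then $\delta Q=-\operatorname{div}Q+\langle x,Q\rangle$. For $e\in H$ we denote by $\hat e$ the associated Gaussian variable on $X$. Integrals without an indicated measure are over $X$ with respect to $\gamma$, and $\|\cdot\|_p$ is the norm of $L^p=L^p(\gamma)$. Vectors carry the norm of $H$ and tensors the Hilbert--Schmidt norm, both written $|\cdot|$. We put $v_\pm=(\pm v)\vee0$. We use the following objects.

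\begin{enumerate}[(i)]
\item $\D^{m,p}$ is the Gaussian Sobolev space with norm $\|v\|_{m,p}=\sum_{j=0}^m\|\nabla^jv\|_p$, and $\D^\infty=\bigcap_{m,p<\infty}\D^{m,p}$.

\item $P_s$ is the Ornstein--Uhlenbeck semigroup, with generator $-\delta\nabla$:
\[
P_sv(x)=\E\, v\big(e^{-s}x+\sqrt{1-e^{-2s}}\,Y\big),
\]
where $Y$ has law $\gamma$. It is symmetric, and $\nabla P_sv=e^{-s}P_s\nabla v$.

\item If $\nu\ge0$ and $\sqrt\nu\in\D^{1,2}$, the Fisher information of $\nu$ is
\[
\cI(\nu)\coloneqq4\|\nabla\sqrt\nu\|_2^2=\int\frac{|\nabla\nu|^2}{\nu},
\]
with the convention $0/0=0$. Otherwise $\cI(\nu)=\infty$. The functional $\cI$ is subadditive and homogeneous of degree one.

\item For $p\ge2$, $\alpha\in(0,1)$ and $w\in L^p$,
\[
K_p(t,w)\coloneqq\inf_{g\in\D^{1,p}}\big(\|w-g\|_p+t\|g\|_{1,p}\big),
\qquad
[w]_{\alpha,p}\coloneqq\sup_{0<t\le1}t^{-\alpha}K_p(t,w).
\]
Thus $[\cdot]_{\alpha,p}$ is a norm for the Besov space $(L^p,\D^{1,p})_{\alpha,\infty}$.
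\end{enumerate}

The following standard facts are used without comment (see \cite[Ch.\ 5]{Bogachev}, \cite[Ch.\ 1]{Nualart}). The chain rule holds for Lipschitz, piecewise $C^1$ functions, and $\nabla v=0$ a.e.\ on each level set of $v$. If $v\in\D^{1,2}$ and $v,|\nabla v|\in L^p$ with $p\ge 2$, then $v\in\D^{1,p}$. For $p\ge2$, closed balls of $\D^{m,p}$ are closed in $L^2$.

\subsection{Estimates for the Ornstein--Uhlenbeck semigroup}

In the next lemma, \eqref{eq:revLSI} is a form of the reverse logarithmic Sobolev inequality \cite[Section 5.5]{BGL}, and (ii) is an inequality of Donsker and Varadhan \cite{DV}. We recall the short proofs.

\begin{lemma}\label{lem:OU}
Let $s>0$.
\begin{enumerate}[(i)]
\item If $\Phi\in L^2$, then $|\nabla P_s\Phi|^2\le P_s(\Phi^2)/(2s)$. If moreover $\Phi\ge0$ and $\Phi\not\equiv0$, then
\begin{equation}\label{eq:revLSI}
\frac{|\nabla P_s\Phi|^2}{(P_s\Phi)^2}\le\frac1s\log\frac{P_s(\Phi^2)}{(P_s\Phi)^2}.
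\end{equation}
\item If $\mu\ge0$ and $\Phi$ are bounded and $\inf\Phi>0$, then
\[
\int\mu\log\frac{P_s\Phi}{\Phi}\ge-\frac s4\,\cI(\mu).
\]
\item Let $X=\R^n$ and $q\ge2$. If $W$ is a smooth map into a Euclidean space and $W$, $\nabla W$ have polynomial growth, then
\[
\|W-P_sW\|_q^q\le2^qq^2s\int|W|^{q-2}|\nabla W|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $\Phi_x=\Phi(e^{-s}x+\sqrt{1-e^{-2s}}\,Y)$. For a unit vector $e\in H$,
\[
\langle\nabla P_s\Phi(x),e\rangle=(e^{2s}-1)^{-1/2}\,\E[\Phi_x\,\hat e(Y)],
\]
and $e^{2s}-1\ge2s$. The first claim follows from the Cauchy--Schwarz inequality. For the second let $\rho=\Phi_x/\E\Phi_x$. By Jensen's inequality, for all $\tau\in\R$,
\[
\tau\,\E[\rho\,\hat e(Y)]\le\E[\rho\log\rho]+\log\E e^{\tau\hat e(Y)}\le\log\E\rho^2+\frac{\tau^2}2 .
\]
Hence $(\E[\rho\,\hat e(Y)])^2\le2\log\E\rho^2$, which gives \eqref{eq:revLSI}.

(ii) We may assume $\cI(\mu)<\infty$. For $t>0$,
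\[
\frac d{dt}\int\mu\log P_t\Phi=\int\Big(\mu|\nabla\log P_t\Phi|^2-\langle\nabla\mu,\nabla\log P_t\Phi\rangle\Big)\ge-\frac14\cI(\mu).
\]

(iii) Let $Z=|W|^{q/2-1}W$. Then $|W(x)-W(y)|^q\le2^{q-2}|Z(x)-Z(y)|^2$ and $|\nabla Z|\le\frac q2|W|^{q/2-1}|\nabla W|$. By Jensen's inequality and the spectral theorem,
\[
\|W-P_sW\|_q^q\le2^{q-1}\int\langle Z,Z-P_sZ\rangle\le2^{q-1}s\|\nabla Z\|_2^2.\qedhere
\]
\end{proof}

Applying (i) to $w-g$ and the commutation relation to $g$, we obtain, for $p\ge2$,
\begin{equation}\label{eq:Kgrad}
\|\nabla P_{t^2}w\|_p\le t^{-1}K_p(t,w)\le t^{\alpha-1}[w]_{\alpha,p}\qquad\forall t\in(0,1].
\end{equation}

The next lemma plays the role of a Poincar\'e inequality. Given a density $\mu$ and a set $S$, it provides a weight of controlled Fisher information which connects $\mu$ with $S$. This works even where the probability of reaching $S$ is exponentially small.

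\begin{lemma}\label{lem:bridge}
Let $b,s>0$ and let $S\subset X$ be a Borel set. Let $\mu\ge0$ be bounded, with $\int\mu\le1$ and $\cI(\mu)\le b/s$. Then there is a bounded $\bar\nu\ge0$, with $\int\bar\nu\le1$ and $\cI(\bar\nu)\le9b/s$, such that
\begin{equation}\label{eq:bridge}
\frac\theta2\int_{\{P_s\mathbf 1_S\ge e^{-b}\}}\mu\le\int\Theta\mu+3\sqrt{bs}\,\Big(\int|\nabla\Theta|^2\bar\nu\Big)^{1/2}
\end{equation}
for every $\theta\ge0$ and every bounded nonnegative $\Theta\in\D^{1,2}$ with $\Theta\ge\theta$ on $S$.
\end{lemma}

\begin{proof}
We may assume $\mu\not\equiv0$. Let $h=1$ on $S$ and $h=e^{-b}$ elsewhere. For $t\in[0,s]$ define
\[
h_t\coloneqq P_{s-t}h,\qquad\rho_t\coloneqq P_t(\mu/h_0),\qquad\nu_t\coloneqq h_t\rho_t,\qquad\bar\nu\coloneqq\frac1s\int_0^s\nu_t\,dt .
\]
Then $\nu_0=\mu$ and $\int\nu_t=\int\mu\le1$. The functions $h_t$, $\rho_t$ are uniformly bounded. As curves in $L^2$ they are continuous on $[0,s]$ and $C^1$ on $(0,s)$, where they lie in the domain of the generator. This justifies the differentiations below.

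Integration by parts gives
\[
\frac d{dt}\int\rho_th_t\log h_t=\int|\nabla\log h_t|^2\nu_t .
\]
Since $-b\le\log h_t\le0$, it follows that
\begin{equation}\label{eq:bridge1}
\frac1s\int_0^s\!\!\int|\nabla\log h_t|^2\nu_t\,dt\le\frac bs .
\end{equation}
Next, $P_s(h^2)/(P_sh)^2\le1/P_sh\le e^b$, so $|\nabla\log h_0|^2\le b/s$ by \eqref{eq:revLSI}. We also have $|\nabla\rho_t|^2\le(P_t|\nabla\rho_0|)^2\le\rho_tP_t(|\nabla\rho_0|^2/\rho_0)$ and $P_th_t=h_0$. Therefore
\begin{equation}\label{eq:bridge2}
\int|\nabla\log\rho_t|^2\nu_t\le\int h_0\frac{|\nabla\rho_0|^2}{\rho_0}=\int\frac{|\nabla\mu-\mu\nabla\log h_0|^2}{\mu}\le\frac{4b}s .
\end{equation}
Put $D_t=|\nabla\log h_t|+|\nabla\log\rho_t|$. By \eqref{eq:bridge1} and \eqref{eq:bridge2},
\[
\frac1s\int_0^s\!\!\int D_t^2\nu_t\,dt\le\frac{9b}s .
\]
As $|\nabla\nu_t|\le D_t\nu_t$, the Cauchy--Schwarz inequality in $t$ gives $\cI(\bar\nu)\le9b/s$. Moreover
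\[
\frac d{dt}\int\Theta\nu_t=\int\langle\nabla\Theta,\rho_t\nabla h_t-h_t\nabla\rho_t\rangle\le\int|\nabla\Theta|D_t\nu_t ,
\]
so $\int\Theta\nu_s$ is at most the right hand side of \eqref{eq:bridge}. Finally $h_0\le P_s\mathbf 1_S+e^{-b}$, and thus
\[
\int\Theta\nu_s\ge\theta\int_S\rho_s=\theta\int\mu\,\frac{P_s\mathbf 1_S}{h_0}\ge\frac\theta2\int_{\{P_s\mathbf 1_S\ge e^{-b}\}}\mu .\qedhere
\]
\end{proof}

\subsection{Finite dimensional sections}

Let $H_0\subset H$ be a subspace with orthonormal basis $e_1,\dots,e_k$. Denote by $\gamma_0$ the standard Gaussian measure on $H_0$ and by $\gamma_0^\perp$ the law of $x-\sum_{i\le k}\hat e_i(x)e_i$. Then $\gamma$ is the image of $\gamma_0^\perp\otimes\gamma_0$ under $(y,z)\mapsto y+z$. The sections of a function $w$ along $H_0$ are the functions
\[
w_y\colon H_0\to\R,\qquad z\mapsto w(y+z),
\]
considered up to equality a.e. The expression ``almost every section'' refers to $\gamma_0^\perp$. If $g\in\D^{m,p}$, then almost every $g_y$ is in $W^{m,p}_{\rm loc}(H_0)$, and its derivatives are the restrictions of those of $g$. We write $B_R$ for the ball of $H_0$ with center $0$ and radius $R$.

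\begin{lemma}\label{lem:sections}
If $0<\sigma<\alpha-k/p$ and $R>0$, then
\[
\Big(\int\|w_y\|_{C^\sigma(B_R)}^p\,d\gamma_0^\perp(y)\Big)^{1/p}\le C[w]_{\alpha,p},
\]
where $C$ depends only on $k,p,\alpha,\sigma,R$.
\end{lemma}

\begin{proof}
Suppose $[w]_{\alpha,p}=1$. For $j\ge0$ choose $g_j$ with $\|w-g_j\|_p+2^{-j}\|g_j\|_{1,p}\le2\cdot2^{-j\alpha}$, and let $d_0=g_0$, $d_j=g_j-g_{j-1}$. Then $w=\sum d_j$ in $L^p$ and $\|d_j\|_p+2^{-j}\|\nabla d_j\|_p\le C2^{-j\alpha}$. Morrey's inequality on balls of radius $t\le1$ gives, for functions $d$ on $H_0$,
\[
\|d\|_{C^\sigma(B_R)}\le Ct^{-\sigma-k/p}\big(\|d\|_{L^p(B_{R+2})}+t\|\nabla d\|_{L^p(B_{R+2})}\big).
\]
We apply it to $(d_j)_y$ with $t=2^{-j}$. The density of $\gamma_0$ is bounded below on $B_{R+2}$, so the $L^p(\gamma_0^\perp)$ norm of $\|(d_j)_y\|_{C^\sigma(B_R)}$ is at most $C2^{-j(\alpha-\sigma-k/p)}$. It remains to sum over $j$.
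\end{proof}

\section{Weak solutions of uniformly elliptic equations on Wiener space}\label{sec:main}

The next assumption is in force in Sections \ref{sec:energy}--\ref{sec:linear}. Symmetry of $a$ is not required.

\begin{assumption}\label{ass:a}
$\Lambda\ge1$, and $a$ is a weakly measurable map from $X$ to the bounded operators on $H$ such that
\[
\langle a(x)\xi,\xi\rangle\ge|\xi|^2,\qquad|a(x)\xi|\le\Lambda|\xi|\qquad\forall x\in X,\ \xi\in H .
\]
\end{assumption}

\subsection{Energy estimates}\label{sec:energy}

The function $v$ considered in this subsection and the next one will later be the normalized difference between a solution and its approximation.

\begin{assumption}\label{ass:v}
$p\ge4$, $v\in\D^{1,2}$ and $\|v\|_p=1$. There are $Q\in L^2(\gamma;H)$, $r\in L^2$, a function $\beta\ge0$ and a number $N>0$ such that
\begin{gather}
\int\langle a\nabla v+Q,\nabla\varphi\rangle=\int r\varphi\qquad\forall\varphi\in\D^{1,2},\label{eq:v}\\
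|Q|\le\beta,\qquad|vr|\le\beta|\nabla v|+\beta^2,\qquad\|\beta\|_p\le N.\label{eq:beta}
\end{gather}
\end{assumption}

If $v$ satisfies this assumption, then so does $-v$.

\begin{lemma}\label{lem:cacc}
Under Assumption \ref{ass:v}, $\cI(v_+^p)+\cI(v_-^p)\le6p^2N^2$.
\end{lemma}

\begin{proof}
Take $\varphi=v(|v|\wedge\ell)^{p-2}$ in \eqref{eq:v}, with $\ell>0$. Then $\nabla\varphi=\omega\nabla v$, where $\omega=(p-1)|v|^{p-2}$ on $\{|v|<\ell\}$ and $\omega=\ell^{p-2}$ elsewhere. Since $|\varphi|\le\omega|v|$, \eqref{eq:beta} gives
\[
\int\omega|\nabla v|^2\le\int\omega\big(2\beta|\nabla v|+\beta^2\big).
\]
By the inequalities of Young and H\"older, $\int\omega|\nabla v|^2\le6\int\omega\beta^2\le6(p-1)N^2$. Letting $\ell\to\infty$ we obtain $v_\pm^{p/2}\in\D^{1,2}$ and $\int|v|^{p-2}|\nabla v|^2\le6N^2$, which is the claim.
\end{proof}

The classical logarithmic estimate concerns $\log(\sup v-v)$. In the following version the supremum is replaced by a function $M$, and the cutoff by the weight $M^p$.

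\begin{lemma}\label{lem:log}
Let Assumption \ref{ass:v} hold, and let $\nu\ge1+ev_+^p$ with $\cI(\nu)<\infty$. Define
\[
M\coloneqq\nu^{1/p},\qquad z\coloneqq v_+/M,\qquad\Theta\coloneqq\log\big(2p(1-z)\big).
\]
Then $\Theta\in\D^{1,2}$, $0\le\Theta\le\log(2p)$, $\Theta=\log(2p)$ on $\{v\le0\}$, and
\begin{equation}\label{eq:log}
\int\Theta v_+^p\le\int\nu,\qquad\int|\nabla\Theta|^2\nu\le48\Big(\Lambda^2\cI(\nu)+p^2N^2\int\nu\Big).
\end{equation}
\end{lemma}

\begin{proof}
We have $0\le z\le e^{-1/p}$, hence
\begin{equation}\label{eq:z}
1\le\frac1{1-z}\le2p .
\end{equation}
This gives the pointwise statements. The first inequality in \eqref{eq:log} holds because $v_+^p=z^p\nu$ and $\Theta z^p\le2p(1-z)e^{-p(1-z)}\le1$.

For $\ell>1$ put
\[
\omega\coloneqq(M\wedge\ell)^{p-2},\qquad\varphi\coloneqq\omega M\frac z{1-z}=\frac{\omega v_+}{1-z}.
\]
Since $\nu\ge1$, we have $M\in\D^{1,2}$. Moreover $z$, $\Theta$ and $\varphi$ are Lipschitz functions of the pair $(M,v_+)$ on the set $\{M\ge1,\ 0\le v_+\le e^{-1/p}M\}$, so they belong to $\D^{1,2}$. Let
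\[
\Gamma\coloneqq M|\nabla\Theta|=\frac{M|\nabla z|}{1-z},\qquad\beta'\coloneqq\Lambda|\nabla M|+\beta .
\]
On $\{v\le0\}$ the functions $\varphi$, $\nabla\varphi$, $\Gamma$ vanish a.e. On $\{v>0\}$ we have $\nabla v=M\nabla z+z\nabla M$, so
\[
a\nabla v+Q=Ma\nabla z+Q',\qquad|Q'|\le\beta' .
\]
We also have
\[
\nabla\varphi=\frac{\omega M\nabla z}{(1-z)^2}+\frac z{1-z}\nabla(\omega M),\qquad|\nabla(\omega M)|\le p\,\omega|\nabla M|\le\frac{p\,\omega\beta'}\Lambda .
\]
Using \eqref{eq:z} we find
\[
\langle a\nabla v+Q,\nabla\varphi\rangle
\ge\omega\Gamma^2-\frac{\omega\beta'\Gamma}{1-z}-\frac{p\,\omega\beta'}{\Lambda(1-z)}\big(\Lambda(1-z)\Gamma+\beta'\big)
\ge\omega\big(\Gamma^2-3p\beta'\Gamma-2p^2\beta'^2\big),
\]
while \eqref{eq:beta} gives
\[
|r\varphi|\le\frac{\omega\beta}{1-z}\big((1-z)\Gamma+|\nabla M|+\beta\big)\le\omega\big(\beta'\Gamma+2p\beta'^2\big).
\]
Thus \eqref{eq:v} implies $\int\omega\Gamma^2\le\int\omega(4p\beta'\Gamma+4p^2\beta'^2)$. All these integrals are finite, and Young's inequality yields $\int\omega\Gamma^2\le24p^2\int\omega\beta'^2$. Letting $\ell\to\infty$,
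\[
\int|\nabla\Theta|^2\nu\le48\Lambda^2p^2\int M^{p-2}|\nabla M|^2+48p^2\int M^{p-2}\beta^2 .
\]
Here $p^2\int M^{p-2}|\nabla M|^2=\cI(\nu)$, and $\int M^{p-2}\beta^2\le N^2(\int\nu)^{1-2/p}\le N^2\int\nu$.
\end{proof}

\subsection{Separation of the positive and negative parts}

We now construct a slowly varying function which is positively correlated with $|v|^{p-2}v$. The factor $\log p$ in its gradient bound is the source of all the regularity proved below. Set
\[
C_0\coloneqq3\cdot10^4,\qquad p_0\coloneqq e^{C_0\Lambda}.
\]

\begin{proposition}\label{prop:sep}
Let Assumption \ref{ass:v} hold with $p\ge p_0$. Then there is $\phi\in\D^{1,p}$ such that
\[
\|\phi\|_p\le1,\qquad\|\nabla\phi\|_p\le10\,C_0\Lambda N\frac p{\log p},\qquad\int|v|^{p-2}v\,\phi\ge\frac15 .
\]
\end{proposition}

\begin{proof}
Define
\[
L\coloneqq5pN,\qquad b\coloneqq\frac{\log p}{C_0\Lambda},\qquad s\coloneqq\frac b{L^2}.
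\]
Then $1\le b\le p/2$ and $\sqrt{bs}=b/L$. By Lemma \ref{lem:cacc},
\begin{equation}\label{eq:Iv}
\cI(v_+^p)+\cI(v_-^p)\le\frac6{25}L^2 .
\end{equation}

We first show that the set
\[
\Omega\coloneqq\{v>0,\ P_s\mathbf 1_{\{v\le0\}}\ge e^{-b}\}\cup\{v<0,\ P_s\mathbf 1_{\{v\ge0\}}\ge e^{-b}\}
\]
satisfies
\begin{equation}\label{eq:bad}
\int_\Omega|v|^p\le\frac1{100}.
\end{equation}
For $\ell>0$ let $\mu=(v_+\wedge\ell)^p$. By \eqref{eq:Iv}, $\cI(\mu)\le L^2=b/s$. Let $\bar\nu$ be given by Lemma \ref{lem:bridge} with $S=\{v\le0\}$, and put $\nu=1+ev_+^p+\bar\nu$. Then
\[
\int\nu\le5,\qquad\cI(\nu)+p^2N^2\int\nu\le\Big(\frac{6e}{25}+9+\frac15\Big)L^2\le10L^2 .
\]
The function $\Theta$ of Lemma \ref{lem:log} therefore satisfies $\int\Theta\mu\le5$ and $\int|\nabla\Theta|^2\bar\nu\le(22\Lambda L)^2$. Inequality \eqref{eq:bridge} with $\theta=\log p$ gives
\[
\frac{\log p}2\int_\Omega\mu\le5+66\Lambda b\le71\Lambda b=\frac{71\log p}{C_0}.
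\]
We let $\ell\to\infty$ and repeat the argument for $-v$. This gives $\int_\Omega|v|^p\le284/C_0$, and \eqref{eq:bad} follows.

Now define
\[
A_\pm\coloneqq\big(P_s(v_\pm^b)\big)^{1/b},\qquad A\coloneqq\big(P_s|v|^p\big)^{1/p},\qquad\phi\coloneqq A_+-A_- .
\]
We have $0\le A_\pm\le A$ and $\|A\|_p=1$, so $\|\phi\|_p\le1$. Suppose $v_+\not\equiv0$. Since $P_s(v_+^{2b})\le A^{2b}$, inequality \eqref{eq:revLSI} gives, for every $\varepsilon>0$,
\[
\big|\nabla\big(P_s(v_+^b)+\varepsilon\big)^{1/b}\big|\le\frac{A_+}{\sqrt{bs}}\Big(2\log\frac A{A_+}\Big)^{1/2}\le\frac A{\sqrt{bs}} .
\]
Hence $A_+\in\D^{1,p}$ and $\|\nabla A_+\|_p\le L/b$. This is trivially true if $v_+\equiv0$, and the same holds for $A_-$. So $\|\nabla\phi\|_p\le2L/b$, which is the stated bound.

It remains to estimate
\begin{equation}\label{eq:pair}
\int|v|^{p-2}v\,\phi=\int\big(v_+^{p-1}A_++v_-^{p-1}A_-\big)-\int\big(v_+^{p-1}A_-+v_-^{p-1}A_+\big).
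\end{equation}
Let again $\mu=(v_+\wedge\ell)^p$, and let $\Phi=(v_+\wedge\ell)^b+\ell^{-b}$. By the inequality $\tau\ge1+\log\tau$ and Lemma \ref{lem:OU}(ii),
\[
\int v_+^{p-1}\Big(A_++\frac1\ell\Big)\ge\int\mu\Big(\frac{P_s\Phi}\Phi\Big)^{1/b}\ge\int\mu-\frac s{4b}\cI(\mu)\ge\int\mu-\frac{\cI(v_+^p)}{4L^2}.
\]
We let $\ell\to\infty$ and add the same bound for $v_-$. By \eqref{eq:Iv}, the first integral on the right of \eqref{eq:pair} is at least $94/100$. On $\{v>0\}\setminus\Omega$ the Cauchy--Schwarz inequality gives
\[
A_-^b\le\big(P_s\mathbf 1_{\{v\le0\}}\big)^{1/2}A^b\le e^{-b/2}A^b,
\]
that is $A_-\le e^{-1/2}A$. Likewise $A_+\le e^{-1/2}A$ on $\{v<0\}\setminus\Omega$. By H\"older's inequality and \eqref{eq:bad}, the second integral is at most
\[
e^{-1/2}\int|v|^{p-1}A+\int_\Omega|v|^{p-1}A\le e^{-1/2}+\frac1{10}\le\frac{71}{100}.\qedhere
\]
\end{proof}

\subsection{Regularity for equations with measurable coefficients}\label{sec:linear}

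We consider the equation $\delta(a\nabla u)=f+\delta G$ on a set $\{\zeta>0\}$. Here $\zeta$ is a cutoff, by which we mean that
\[
\zeta\in\D^{1,2},\qquad0\le\zeta\le1,\qquad|\nabla\zeta|\le1 .
\]
One can take $\zeta\equiv1$, or a small multiple of the truncated distance to the complement of an open subset of $X$. The equation is understood as
\begin{equation}\label{eq:linear}
\int\langle a\nabla u-G,\nabla(\zeta\varphi)\rangle=\int f\zeta\varphi\qquad\forall\varphi\in\D^{1,2}.
\end{equation}

\begin{theorem}\label{th:linear}
There is an absolute constant $c_0>0$ with the following property. Let Assumption \ref{ass:a} hold, let $p\ge p_0$, and put
\[
\alpha_p\coloneqq\frac{c_0}{\Lambda^2}\,\frac{\log p}p .
\]
If $\zeta$ is a cutoff and $u\in\D^{1,2}\cap L^p$, $f\in L^p$, $G\in L^p(\gamma;H)$ satisfy \eqref{eq:linear}, then
\begin{equation}\label{eq:main}
[\zeta u]_{\alpha_p,p}\le7\big(\|u\|_p+\|f\|_p+\|G\|_p\big).
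\end{equation}
If moreover $p>\exp(k\Lambda^2/c_0)$, then almost every section of $\zeta u$ along any given $k$-dimensional subspace of $H$ is locally H\"older continuous, with every exponent in $(0,\alpha_p-k/p)$.
\end{theorem}

\begin{proof}
The last statement follows from \eqref{eq:main} and Lemma \ref{lem:sections}. To prove \eqref{eq:main} we may assume $\|u\|_p+\|f\|_p+\|G\|_p=1$. For $g\in\D^{1,p}$ define
\[
\beta_g\coloneqq|u-g|+\zeta|\nabla g|+|f|+|G|,\qquad E(g)\coloneqq\|\zeta(u-g)\|_p,\qquad N(g)\coloneqq\|\beta_g\|_p .
\]
We claim that for every $g\in\D^{1,p}$ there is $g'\in\D^{1,p}$ such that
\begin{equation}\label{eq:step}
E(g')\le e^{-1/(100p)}E(g),\qquad N(g')\le\Big(1+\frac{C_1\Lambda^2}{\log p}\Big)N(g),
\end{equation}
where $C_1=2C_0+1$.

Write $E=E(g)$. If $E=0$ we take $g'=g$. Otherwise $N(g)\ge E>0$, and we put
\[
v=\frac{\zeta(u-g)}E,\qquad
Q=\frac{a\big(\zeta\nabla g-(u-g)\nabla\zeta\big)-\zeta G}E,\qquad
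r=\frac{\zeta f-\langle a\nabla u-G,\nabla\zeta\rangle}E .
\]
Then $a\nabla v+Q=\zeta(a\nabla u-G)/E$, so \eqref{eq:linear} becomes \eqref{eq:v}. Furthermore $|Q|\le\Lambda\beta_g/E$ and
\[
vr=\frac{\zeta^2(u-g)f}{E^2}-\frac{u-g}E\langle a\nabla v+Q,\nabla\zeta\rangle .
\]
Hence Assumption \ref{ass:v} holds with $\beta=2\Lambda\beta_g/E$ and $N=2\Lambda N(g)/E$. Let $\phi$ be given by Proposition \ref{prop:sep}, and set
\[
\eta\coloneqq\frac1{10p},\qquad\varepsilon\coloneqq\frac E{2N(g)},\qquad g'\coloneqq g+\frac{\eta E\phi}{\zeta\vee\varepsilon},\qquad\psi\coloneqq\frac{\zeta\phi}{\zeta\vee\varepsilon}.
\]
Then $\zeta(u-g')=E(v-\eta\psi)$. We have $|\psi|\le|\phi|$, $|\psi-\phi|\le|\phi|\mathbf 1_{\{\zeta<\varepsilon\}}$, and $\|v\mathbf 1_{\{\zeta<\varepsilon\}}\|_p\le\varepsilon N(g)/E=1/2$. Therefore
\[
\int|v|^{p-2}v\,\psi\ge\frac15-2^{1-p}\ge\frac16 .
\]
Taylor's formula and H\"older's inequality now give
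\[
\|v-\eta\psi\|_p^p\le1-\frac{p\eta}6+\frac{p^2\eta^2}2(1+\eta)^{p-2}\le1-\frac1{60}+\frac{e^{1/10}}{200}\le\frac{99}{100},
\]
which implies the first inequality in \eqref{eq:step}. For the second, observe that $\zeta|\nabla(\zeta\vee\varepsilon)^{-1}|\le1/\varepsilon$. Thus
\[
N(g')-N(g)\le\|g'-g\|_p+\|\zeta\nabla(g'-g)\|_p\le\eta E\Big(\frac2\varepsilon+\|\nabla\phi\|_p\Big)\le\Big(4\eta+\frac{2C_0\Lambda^2}{\log p}\Big)N(g).
\]
The claim is proved.

Starting from $g_0=0$, we obtain a sequence $g_j$ with
\[
E(g_j)\le e^{-j/(100p)},\qquad N(g_j)\le e^{jC_1\Lambda^2/\log p}.
\]
Since $\|g_j\|_p\le1+N(g_j)$, we also have
\[
\|\zeta g_j\|_{1,p}\le2\|g_j\|_p+\|\zeta\nabla g_j\|_p\le5e^{jC_1\Lambda^2/\log p}.
\]
Given $t\in(0,1]$, let $j$ be the integer part of $\frac{\log p}{2C_1\Lambda^2}\log\frac1t$. With $c_0=1/(200C_1)$ we get
\[
K_p(t,\zeta u)\le E(g_j)+t\|\zeta g_j\|_{1,p}\le2t^{\alpha_p}+5t^{1/2}\le7t^{\alpha_p}.\qedhere
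\]
\end{proof}

The order of $\alpha_p$ in $p$ is optimal for every ellipticity ratio greater than one.

\begin{proposition}\label{prop:sharp}
Let $\dim H=\infty$ and $\Lambda>1$. There is $C$, depending only on $\Lambda$, such that the following holds for all large $p$. There exist a symmetric $a$ satisfying Assumption \ref{ass:a}, a cutoff $\zeta$, and a bounded solution $u\in\D^{1,2}$ of \eqref{eq:linear} with $f=0$, $G=0$, such that $[\zeta u]_{\alpha,p}=\infty$ whenever $C\log p/p<\alpha<1$.
\end{proposition}

\begin{proof}
Fix $\kappa\in(0,1/2)$ with $(1+\kappa)^2\le\Lambda(1-\kappa)$, and let $n\ge3$. On the unit sphere of $\R^n$, with gradient $\nabla_S$ and Laplacian $\Delta_S$, put $V(\xi)=\kappa|\xi_1|$. Let $\lambda_n>0$ be the minimum of
\[
\int_{S^{n-1}}|\nabla_SU|^2e^{(n-2)V}d\xi\Big/\int_{S^{n-1}}U^2e^{(n-2)V}d\xi
\]
over nonzero functions which are odd in $\xi_1$, and let $U$ be a minimizer. The weight is even and Lipschitz, so $U\in W^{2,q}$ for all $q<\infty$ and
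\begin{equation}\label{eq:eigen}
\Delta_SU+(n-2)\langle\nabla_SV,\nabla_SU\rangle+\lambda_nU=0 .
\end{equation}
The density of $\xi_1$ is proportional to $(1-t^2)^{(n-3)/2}$, which lies between $e^{-(n-2)t^2}$ and $1$ for $|t|\le1/2$. We test the quotient with $(-1)\vee(8\xi_1/\kappa)\wedge1$, and keep only the region $\kappa/4\le|\xi_1|\le3\kappa/4$ in the denominator. This gives
\[
\lambda_n\le\frac{(8/\kappa)\,e^{(n-2)\kappa^2/8}}{(\kappa/2)\,e^{3(n-2)\kappa^2/16}}=\frac{16}{\kappa^2}\,e^{-(n-2)\kappa^2/16}.
\]

Define $\sigma\in(0,\lambda_n]$ by $\sigma(n-2+\sigma)=\lambda_n$. With $\xi=x/|x|$, let
\[
w(x)=|x|^\sigma U(\xi),\qquad Z(x)=\frac{n-2}{n-2+\sigma}\,|x|^{\sigma-1}\langle\nabla_SV,\nabla_SU\rangle(\xi)\,\xi .
\]
By \eqref{eq:eigen}, $\operatorname{div}(\nabla w+Z)=0$ away from the origin. The field is $O(|x|^{\sigma-1})$, so this holds in $\R^n$ in the sense of distributions. Since $|Z|\le\kappa|\nabla w|$, there is a measurable field $\Sigma$ of symmetric matrices (multiples of reflections) with operator norm at most $\kappa$ and $\Sigma\nabla w=Z$. Define $R\in(0,1)$ by $e^{R^2/2}=1+\kappa$. Let
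\[
a(x)=\frac{e^{|x|^2/2}}{1-\kappa}\big(I+\Sigma(x)\big)\quad\text{if }|x|<R,\qquad a(x)=I\quad\text{otherwise},
\]
let $\zeta=(R-|x|)_+$, and let $u=\chi w$, where $\chi\in C_c^\infty(\R^n)$ equals $1$ for $|x|\le R$. Then Assumption \ref{ass:a} and \eqref{eq:linear} hold in $\R^n$ with $f=0$, $G=0$. We transfer these objects to $X$ through coordinates $\hat e_1,\dots,\hat e_n$, taking $a=I$ on the orthogonal complement of $H_0=\operatorname{span}\{e_1,\dots,e_n\}$.

Almost every section of $\zeta u$ along $H_0$ equals $\zeta w$, which has no H\"older exponent larger than $\sigma$ at the origin. By Lemma \ref{lem:sections}, $[\zeta u]_{\alpha,p}=\infty$ if $\sigma+n/p<\alpha<1$. For $n=2+\lceil16\kappa^{-2}\log p\rceil$ we have $\sigma+n/p\le C\log p/p$.
\end{proof}

\begin{remark}
The same example shows that the H\"older exponent on $k$-dimensional sections must tend to zero as $k\to\infty$. So no single H\"older exponent along all of $H$ can be expected in Theorem \ref{th:linear}.
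\end{remark}

\subsection{Smoothness of solutions of quasilinear equations}

We turn to the equation $\delta(\cA(\nabla u))+\lambda u=f$, that is
\begin{equation}\label{eq:nonlinear}
\int\Big(\langle\cA(\nabla u),\nabla\varphi\rangle+\lambda u\varphi\Big)=\int f\varphi\qquad\forall\varphi\in\D^{1,2}.
\end{equation}
From now on the following assumption is in force.

\begin{assumption}\label{ass:A}
$\lambda\ge0$, and $\cA\colon H\to H$ is infinitely Fr\'echet differentiable with $\cA(0)=0$. There are constants $\Lambda=\Lambda_1,\Lambda_2,\dots$ such that, for all $j\ge1$ and all vectors in $H$,
\[
\langle D\cA(\xi)\eta,\eta\rangle\ge|\eta|^2,\qquad|D^j\cA(\xi)[\eta_1,\dots,\eta_j]|\le\Lambda_j|\eta_1|\cdots|\eta_j| .
\]
\end{assumption}

The condition $\cA(0)=0$ is only a normalization, because $\delta(\cA(0))$ belongs to $\D^\infty$ and can be moved into $f$. Thus \eqref{eq:nonlinear} covers the Euler--Lagrange equation of \eqref{eq:J}.

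We first work in $\R^n$, with $f\in C_b^\infty(\R^n)$, which means that $f$ and all its derivatives are bounded. A solution $u\in\D^{1,2}$ is then of class $C^\infty$ by the classical interior theory \cite[Ch.\ 4]{LU}. Put $W_m=\nabla^mu$ and $a=D\cA(\nabla u)$, so that $a$ satisfies Assumption \ref{ass:a}. For $\mathbf i=(i_1,\dots,i_m)\in\{1,\dots,n\}^m$ write $\partial_{\mathbf i}=\partial_{i_1}\cdots\partial_{i_m}$. The relation $\partial_i\delta Q=\delta\partial_iQ+Q_i$ gives
\begin{equation}\label{eq:diff}
\delta\big(a\nabla\partial_{\mathbf i}u+R_{m,\mathbf i}\big)+\lambda\partial_{\mathbf i}u=\partial_{\mathbf i}f-T_{m,\mathbf i},
\end{equation}
where
\[
R_{m,\mathbf i}\coloneqq\partial_{\mathbf i}[\cA(\nabla u)]-a\nabla\partial_{\mathbf i}u,\qquad
T_{m,\mathbf i}\coloneqq\sum_{l=1}^m\Big(\prod_{j\ne l}\partial_{i_j}\Big)[\cA_{i_l}(\nabla u)] .
\]
In particular $R_1=0$ and $T_1=\cA(\nabla u)$. By Fa\`a di Bruno's formula, $R_{m,\mathbf i}$ is a sum over the partitions $\pi$ of $\{1,\dots,m\}$ into $|\pi|\ge2$ blocks. The term given by $\pi$ is $D^{|\pi|}\cA(\nabla u)$ applied to the vectors $\nabla(\prod_{j\in P}\partial_{i_j})u$, $P\in\pi$. We bound it by Assumption \ref{ass:A} and sum the squares over $\mathbf i$. The sum factorizes over the blocks, and we obtain, with $R_0=0$,
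\begin{equation}\label{eq:RT}
|R_m|\le\sum_{|\pi|\ge2}\Lambda_{|\pi|}\prod_{P\in\pi}|W_{|P|+1}|,\qquad|T_m|\le m\big(\Lambda|W_m|+|R_{m-1}|\big).
\end{equation}
These bounds do not involve $n$, and contain no derivative of $u$ of order greater than $m$.

The next lemma is needed only to make the integrals below finite, so its constants may depend on $n$.

\begin{lemma}\label{lem:growth}
Let $X=\R^n$, $f\in C_b^\infty(\R^n)$, and let $u\in\D^{1,2}$ solve \eqref{eq:nonlinear}. Then $u$ and all its derivatives have polynomial growth.
\end{lemma}

\begin{proof}
We have $\langle\cA(\xi),\xi\rangle\ge|\xi|^2$. Equation \eqref{eq:diff} with $m=1$ and the convexity of the norm therefore give $\delta(a\nabla|W_1|)+|W_1|\le|\nabla f|$ where $W_1\ne0$. Let $w=(|W_1|-K)_+$, where $K>\sup|\nabla f|$. Multiplying by $\chi^2w$, with $\chi\in C_c^\infty(\R^n)$, we obtain $\int\chi^2w^2\le\Lambda^2\int|\nabla\chi|^2w^2$. Since $w\in L^2$, letting $\chi\uparrow1$ with $\sup|\nabla\chi|\to0$ gives $w=0$. So $\nabla u$ is bounded.

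Fix $x_0$ and let $\rho=(1+|x_0|)^{-1}$. The function $\tilde u(y)=\rho^{-1}(u(x_0+\rho y)-u(x_0))$ solves, in the unit ball,
\[
\operatorname{div}\cA(\nabla\tilde u)=\rho\langle x_0+\rho y,\cA(\nabla\tilde u)\rangle+\lambda\rho\big(u(x_0)+\rho\tilde u\big)-\rho f(x_0+\rho y).
\]
The $C^1$ norm of $\tilde u$, and the coefficients of this equation with all their derivatives, are bounded uniformly in $x_0$. The interior $C^{1,\alpha}$ and Schauder estimates \cite[Chs.\ 6 and 13]{GT} give $|\nabla^m\tilde u(0)|\le C_m$, that is $|W_m(x_0)|\le C_m(1+|x_0|)^{m-1}$.
\end{proof}

\begin{proposition}\label{prop:apriori}
For all $m\ge1$ and $q<\infty$ there is $q'=q'(m,q,\Lambda)<\infty$ such that, in the setting of Lemma \ref{lem:growth},
\begin{equation}\label{eq:apriori}
\|\nabla^mu\|_q\le C .
\end{equation}
The constant $C$ depends only on $m,q,\lambda,\Lambda_1,\dots,\Lambda_m$ and on an upper bound for $\|f\|_{m,q'}$. It does not depend on $n$.
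\end{proposition}

\begin{proof}
The letter $C$ denotes constants of the kind described in the statement. We may assume that $q\ge4$ is an even integer. Write $W=W_m$ and
\[
\cE\coloneqq\int|W|^{q-2}|\nabla W|^2 .
\]
We multiply \eqref{eq:diff} by $|W|^{q-2}\partial_{\mathbf i}u$, sum over $\mathbf i$ and integrate. Since
\[
\sum_{\mathbf i}\big\langle a\nabla\partial_{\mathbf i}u,\nabla(|W|^{q-2}\partial_{\mathbf i}u)\big\rangle
=|W|^{q-2}\Big(\sum_{\mathbf i}\langle a\nabla\partial_{\mathbf i}u,\nabla\partial_{\mathbf i}u\rangle+(q-2)\langle a\nabla|W|,\nabla|W|\rangle\Big),
\]
we get
\begin{equation}\label{eq:energy}
\cE+\int|W|^{q-2}\langle T_m,W\rangle\le(q-1)\int|W|^{q-2}|\nabla W||R_m|+\int|W|^{q-1}|\nabla^mf| .
\end{equation}
For $m=1$ we have $R_1=0$ and $\langle T_1,W\rangle\ge|W|^2$. Hence $\|\nabla u\|_q\le\|\nabla f\|_q$.

Let now $m\ge2$, and suppose that the result holds for all lower orders and all exponents. For $m=2$, \eqref{eq:RT} gives $|R_2|\le\Lambda_2|W|^2$. For $m\ge3$, the only products in \eqref{eq:RT} containing $W$ are multiples of $|W_2||W|$. In both cases
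\[
|R_m|+|T_m|\le C|W|^2+\mathcal P,
\]
where $\mathcal P$ is a polynomial in $|W_1|,\dots,|W_{m-1}|$ which does not depend on $n$. By \eqref{eq:energy}, Young's inequality and the induction hypothesis,
\begin{equation}\label{eq:E}
\cE\le C\big(1+\|W\|_{q+2}^{q+2}\big).
\end{equation}

We now prove an inequality in the opposite direction with a small constant. Since $p\alpha_p\to\infty$, we can fix $p=p(q,\Lambda)\ge p_0$ such that $\alpha\coloneqq\alpha_p$ satisfies
\begin{equation}\label{eq:choice}
\alpha p\ge2(q+3).
\end{equation}
By \eqref{eq:diff} at order $m-1$, each component $\partial_{\mathbf i}u$ of $W_{m-1}$ solves \eqref{eq:linear} with the same $a$, with $\zeta\equiv1$, and with the data
\[
f_{\mathbf i}=\partial_{\mathbf i}f-T_{m-1,\mathbf i}-\lambda\partial_{\mathbf i}u,\qquad G_{\mathbf i}=-R_{m-1,\mathbf i}.
\]
By \eqref{eq:RT} and the induction hypothesis, the tensors $W_{m-1}$, $(f_{\mathbf i})$ and $(G_{\mathbf i})$ have $L^p$ norms at most $C$. We pass from components to tensors by the randomization of Marcinkiewicz and Zygmund. If $\xi_{\mathbf i}$ are independent standard Gaussian variables and $z_{\mathbf i}$ are vectors in a Hilbert space, then
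\[
\Big(\sum|z_{\mathbf i}|^2\Big)^{p/2}\le\E\Big|\sum\xi_{\mathbf i}z_{\mathbf i}\Big|^p\le C_p\Big(\sum|z_{\mathbf i}|^2\Big)^{p/2},
\]
with $C_p$ depending only on $p$. We apply \eqref{eq:main} and \eqref{eq:Kgrad} to $\sum\xi_{\mathbf i}\partial_{\mathbf i}u$, raise to the power $p$, and take the expectation. This gives $\|\nabla P_{t^2}W_{m-1}\|_p\le Ct^{\alpha-1}$, and so
\begin{equation}\label{eq:smoothpart}
\|P_{t^2}W\|_p\le Ct^{\alpha-1}\qquad\forall t\in(0,1].
\end{equation}

For $\tau\ge1$ take $t=\tau^{-1-\alpha/2}$, so that $t^{\alpha-1}/\tau\le\tau^{-\alpha/2}$. By Chebyshev's inequality, Lemma \ref{lem:OU}(iii), \eqref{eq:smoothpart} and \eqref{eq:choice},
\[
\gamma(|W|>2\tau)\le\tau^{-q}\|W-P_{t^2}W\|_q^q+\tau^{-p}\|P_{t^2}W\|_p^p\le C\tau^{-q-2-\alpha}\cE+C\tau^{-q-3}.
\]
We multiply by $\tau^{q+1}$ and integrate over $(\tau_0,\infty)$, using the trivial bound on $(0,\tau_0)$. For every $\tau_0\ge1$ we obtain
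\[
\|W\|_{q+2}^{q+2}\le C\tau_0^{q+2}+C\tau_0^{-\alpha}\cE ,
\]
with $C$ independent of $\tau_0$. We insert \eqref{eq:E} and choose $\tau_0$ large. The norm $\|W\|_{q+2}$ is finite by Lemma \ref{lem:growth}, so it can be absorbed, and \eqref{eq:apriori} follows.
\end{proof}

We can now return to an arbitrary abstract Wiener space.

\begin{theorem}\label{th:hilbert}
Let Assumption \ref{ass:A} hold, let $f\in\D^\infty$, and let $u\in\D^{1,2}$ solve \eqref{eq:nonlinear}. Then $u\in\D^\infty$, and \eqref{eq:apriori} holds for all $m$ and $q$. Almost every section of $u$ along any given finite dimensional subspace of $H$ is of class $C^\infty$. In particular these conclusions hold for every minimizer of the functional \eqref{eq:J} with $f\in\D^\infty$.
\end{theorem}

\begin{proof}
Taking $\varphi=1$ gives $\lambda\int u=\int f$. After subtracting constants we may thus assume $\int u=\int f=0$.

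Let $\{e_i\}$ be an orthonormal basis of $H$. Denote by $H_n$ the span of the $e_i$ with $i\le n$, by $\Pi_n$ the orthogonal projection onto $H_n$, and by $\mathcal V_n$ the subspace of $\D^{1,2}$ formed by the functions of the variables $\hat e_i$, $i\le n$. Choose $C_b^\infty$ functions $f_n$ of these variables, with mean zero, such that $f_n\to f$ in every $\D^{m,q}$. The restriction of $\Pi_n\cA$ to $H_n$ satisfies Assumption \ref{ass:A} with the same constants. By the Poincar\'e inequality and the solvability of equations with strongly monotone Lipschitz operators, there is $u_n\in\mathcal V_n$, with mean zero, which solves \eqref{eq:nonlinear} on $H_n$ with the data $\Pi_n\cA$ and $f_n$. By Proposition \ref{prop:apriori} and the dimension free Poincar\'e inequality in $L^q$, the sequence $u_n$ is bounded in every $\D^{m,q}$.

Let $\tilde u_n\in\mathcal V_n$ be the conditional expectation of $u$ given $\hat e_i$, $i\le n$. Then $\tilde u_n\to u$ in $\D^{1,2}$. We test the equations for $u_n$ and $u$ with $d_n=u_n-\tilde u_n$. By monotonicity,
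\begin{align*}
\|\nabla d_n\|_2^2&\le\int\langle\cA(\nabla u_n)-\cA(\nabla\tilde u_n),\nabla d_n\rangle+\lambda\int d_n^2\\
&=\int(f_n-f)d_n+\int\langle\cA(\nabla u)-\cA(\nabla\tilde u_n),\nabla d_n\rangle+\lambda\int(u-\tilde u_n)d_n .
\end{align*}
Since $\|d_n\|_2\le\|\nabla d_n\|_2$, we obtain
\[
\|\nabla d_n\|_2\le\|f_n-f\|_2+(\Lambda+\lambda)\|u-\tilde u_n\|_{1,2}\to0 .
\]
Hence $u_n\to u$ in $\D^{1,2}$, and the bounds for $u_n$ pass to $u$. Finally, almost every section of $u$ along a finite dimensional subspace belongs to $W^{m,2}_{\rm loc}$ for all $m$, and is therefore smooth.
\end{proof}

\end{document}
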